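\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ob}{\overline{\Omega}}

\begin{document}

\title[Optimal transport with a boundary reservoir]
{Regularity of optimal transport with a boundary reservoir}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We study the transport problem of Figalli and Gigli, in which the boundary of a
  domain can absorb or supply any amount of mass. We show that its regularity
  theory requires no convexity. For densities bounded above and below, the optimal
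  map is continuous in every bounded $C^{1,\kappa}$ domain of $\R^n$ with
  $\kappa>1-2/n$, and this exponent is sharp for $n\ge3$. For $C^3$ domains and
  H\"older densities, the map is globally Lipschitz, which is optimal, and the free
  boundary is a $C^{1,\alpha}$ hypersurface without singular points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain. Let $f,g$ be measurable functions on $\Omega$, possibly of different total mass, such that
\begin{equation}\label{eq:dens}
  \lambda\le f,\,g\le \lambda^{-1}
\end{equation}
for some $\lambda>0$. We call a non-negative measure $\gamma$ on $(\Ob\times\Ob)\setminus(\partial\Omega\times\partial\Omega)$ an \emph{admissible plan} if
\[
  \gamma(E\times\Ob)=\int_E f,\qquad \gamma(\Ob\times E)=\int_E g
  \qquad\text{for all Borel sets }E\subset\Omega .
\]
Nothing is prescribed on $\partial\Omega$, which therefore acts as an infinite reservoir. The problem is to minimize
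\begin{equation}\label{eq:cost}
  \int \tfrac12|x-y|^2\,d\gamma(x,y)
\end{equation}
over admissible plans. It was introduced by Figalli and Gigli \cite{FG}. They showed that it defines a distance, $Wb_2$, for which the heat equation with constant Dirichlet data is a gradient flow. The same construction is used to compare persistence diagrams \cite{DL}, and it extends to metric pairs \cite{Che}.

By \cite{FG}, the optimal plan moves the mass of $f$ by a map $T=Du:\Omega\to\Ob$, with $u$ convex. Let $v$ be the Legendre transform of $u$. The two potentials can be chosen equal to $\frac12|x|^2$ outside $\Omega$ (Proposition \ref{prop:pot}). They then lie above the convex function
\[
  \omega(x):=\tfrac12|x|^2-\tfrac12d(x)^2,\qquad d(x):=\dist(x,\R^n\setminus\Omega).
\]
The \emph{active regions} are the open subsets
\[
  U:=\{u>\omega\},\qquad V:=\{v>\omega\}
\]
of $\Omega$. Up to null sets, $U$ is transported to $V$, the mass in $\Omega\setminus U$ goes to the reservoir, and the mass in $\Omega\setminus V$ comes from it. We refer to $\mathcal F:=\partial U\cap\Omega$ and $\mathcal F^*:=\partial V\cap\Omega$ as the \emph{free boundaries}.

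For the classical transport problem, regularity of the optimal map rests on convexity of the domains \cite{C92,C96,CLW1}. Without convexity the map can jump \cite{C92}. It is then regular outside a closed null set \cite{FK}, whose dimension is at most $n-1$ for smooth data \cite{CLLLW}. In optimal partial transport, the $C^{1,\alpha}$ and $C^{2,\alpha}$ theories of the free boundary \cite{CM,F10,CLW2} also assume convexity.

These results do not decide whether the map $T$ above is continuous, because $U$ and $V$ are unknown sets with no evident convexity or smoothness. To our knowledge, the continuity of $T$ and the regularity of $\mathcal F$ have been open, even when $\Omega$ is a ball. Our first theorem shows that the reservoir makes convexity unnecessary.

\begin{theorem}\label{thm:int}
  Assume \eqref{eq:dens}. Suppose that $\partial\Omega$ is of class $C^{1,\kappa}$ with $1-\frac2n<\kappa\le1$, or that $\Omega$ has an exterior ball at every boundary point. Then $u\in C^1(\Omega)$, and the following hold.
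  \begin{itemize}
    \item[$(i)$] $T$ is a locally bi-H\"older homeomorphism from $U$ onto $V$. If $f,g\in C^{k,\alpha}_{\rm loc}(\Omega)$, with $k\ge0$ and $\alpha\in(0,1)$, it is a $C^{k+1,\alpha}_{\rm loc}$ diffeomorphism.
    \item[$(ii)$] Every $x\in\Omega\setminus U$ has exactly one nearest point on $\partial\Omega$, and this point is $T(x)$.
  \end{itemize}
\end{theorem}

The domain may have any topology. The second alternative in the hypothesis covers all convex domains.

Our second theorem describes the free boundaries and gives regularity up to $\partial\Omega$. We write $\nu(P)$ for the inner unit normal at $P\in\partial\Omega$.

\begin{theorem}\label{thm:glob}
  Suppose that $\partial\Omega$ is of class $C^3$ and that $f,g\in C^\alpha(\Ob)$ are positive, with $\alpha\in(0,1)$.
  \begin{itemize}
    \item[$(i)$] $T$ is Lipschitz in $\Omega$, that is, $u\in C^{1,1}(\Ob)$. It extends to a bi-Lipschitz map from $\overline U$ onto $\overline V$.
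    \item[$(ii)$] There are Lipschitz functions $h,h^*\ge0$ on $\partial\Omega$, with $hh^*=0$, such that
          \begin{align*}
            \Omega\setminus U & =\{P+s\nu(P):\ P\in\partial\Omega,\ 0<s\le h(P)\},   \\
            \Omega\setminus V & =\{P+s\nu(P):\ P\in\partial\Omega,\ 0<s\le h^*(P)\}.
          \end{align*}
    \item[$(iii)$] $\mathcal F$ and $\mathcal F^*$ are (possibly empty) embedded hypersurfaces, locally of class $C^{1,\alpha}$. Moreover, $u|_U\in C^{2,\alpha}_{\rm loc}(\overline U\setminus Z)$, where $Z:=\{h=h^*=0\}\subset\partial\Omega$. If $\partial\Omega$ is $C^\infty$ and $f,g\in C^\infty(\Ob)$, both statements hold with $C^\infty$.
  \end{itemize}
\end{theorem}

\begin{remark}
  The potential solves the obstacle problem
  \[
    \det D^2u=\frac{f}{g(Du)}\,\chi_{\{u>\omega\}},\quad u\geq\omega\quad\text{in }\Omega,\qquad u=\omega\quad\text{on }\partial\Omega .
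  \]
  The determinant jumps across $\mathcal F$. Hence $C^{1,1}$ cannot be improved to $C^2$ when $\mathcal F\neq\emptyset$, for instance when $\int f>\int g$. We do not determine whether $D^2u|_U$ extends continuously to $Z$.
\end{remark}

Finally, the exponent in Theorem \ref{thm:int} cannot be lowered.

\begin{theorem}\label{thm:ex}
  For each $n\ge3$ there are a bounded domain of class $C^{1,1-2/n}$ and positive constant densities for which the optimal map has no continuous representative in $\Omega$.
\end{theorem}

The idea behind Theorem \ref{thm:int} is as follows. For $x\in U$, the convex set $\partial u(x)$ cannot reach the reservoir. A volume estimate shows that it cannot reach $\Omega\setminus V$ either. All its extreme points thus lie in $V$, and Caffarelli's localization theorem makes it a single point. The exponent $1-2/n$ enters as it does for the Dirichlet problem, see \cite{U88,C90a}.

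For Theorem \ref{thm:glob}, we use that $v$ solves a Dirichlet problem near $\{h>0\}$, while $u$ solves one near $\{h^*>0\}$. At points of $Z$, where the two regimes meet, we prove that both potentials grow quadratically. This allows us to apply Savin's boundary estimates \cite{Sav} with scale-invariant constants.

Section \ref{sec:pre} contains the basic identities and the known estimates that we need. Theorems \ref{thm:int}, \ref{thm:glob} and \ref{thm:ex} are proved in Sections \ref{sec:int}, \ref{sec:fb} and \ref{sec:ex}, respectively. The potentials are constructed in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

The next statement is a form of the duality in \cite{FG}. A short proof is given in Section \ref{sec:app}.

\begin{proposition}\label{prop:pot}
  An optimal plan exists. There are convex functions $u,v:\R^n\to\R$, Legendre transforms of each other and equal to $\frac12|\cdot|^2$ on $\R^n\setminus\Omega$, such that every optimal plan is concentrated on the zero set of
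  \[
    G(x,y):=u(x)+v(y)-x\cdot y\ \geq 0 .
  \]
\end{proposition}

Recall that $G(x,y)=0$ is equivalent to $y\in\partial u(x)$, and also to $x\in\partial v(y)$. Exchanging $f$ and $g$ exchanges $(u,U)$ and $(v,V)$. Each statement below therefore has a \emph{dual} version, which we use freely.

Since $\omega(x)=\max_{z\notin\Omega}\big(x\cdot z-\frac12|z|^2\big)$, we have $u,v\ge\omega$. Direct computation gives
\begin{equation}\label{eq:gap}
  G(x,y)=(u-\omega)(x)+(v-\omega)(y)+\tfrac12\big(|x-y|^2-d(x)^2-d(y)^2\big)
\end{equation}
and
\begin{equation}\label{eq:four}
  G(x,\bar y)+G(\bar x,y)-G(x,y)-G(\bar x,\bar y)=(x-\bar x)\cdot(y-\bar y).
\end{equation}
By a \emph{foot} of $x$ we mean a point of $\R^n\setminus\Omega$ nearest to $x$. From \eqref{eq:gap} we read off that
\begin{align}
  x\in U    & \ \Longrightarrow\ \partial u(x)\subset\Omega, \label{eq:inside}                            \\
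  x\notin U & \ \Longrightarrow\ \partial u(x)\setminus\Omega=\{\text{feet of }x\}, \label{eq:feet} \\
  x\notin U & \ \Longrightarrow\ B_{d(x)}(x)\subset V. \label{eq:ball}
\end{align}
The last property is an analogue of the interior ball property in \cite{CM}.

\begin{lemma}\label{lem:MA}
  For every Borel set $E\subset\Omega$, the set $\partial u(E)\setminus\Omega$ is null and
  \[
    \int_{\partial u(E)\cap\Omega}g\le\int_E f,\qquad\text{with equality if }E\subset U.
  \]
  In particular, with $\Lambda:=\lambda^{-2}$, we have $\det D^2u\le\Lambda$ in $\Omega$ and $\det D^2u\ge\Lambda^{-1}$ in $U$, in the Alexandrov sense.
\end{lemma}

\begin{proof}
  If $z\in\partial u(E)\setminus\Omega$, then $\partial v(z)$ contains both $z$ and a point of $E$. Thus $v$ is not differentiable at $z$, which proves the first claim. Let $\gamma$ be optimal. Since $v$ is differentiable almost everywhere,
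  \[
    \int_{\partial u(E)\cap\Omega}g=\gamma(E\times\Omega)\le\gamma(E\times\Ob)=\int_Ef .
  \]
  If $E\subset U$, equality holds by \eqref{eq:inside}.
\end{proof}

We use the following standard facts about a convex function $w$, see \cite{Fbook}.

\begin{itemize}
  \item[(A)] If $\det D^2w\ge\Lambda^{-1}$ and $0\le w\le t$ in a bounded open convex set $K$, then $|K|\le C(n,\Lambda)t^{n/2}$, see \cite[Lemma 2.2]{Moo}.
  \item[(B)] Let $\Lambda^{-1}\le\det D^2w\le\Lambda$ in an open set $O$, and let $\ell$ be a supporting affine function. If $\{w=\ell\}$ contains more than one point, it has no extreme point in $O$ \cite{C90a}.
  \item[(C)] A strictly convex solution of $\det D^2w=F\in[\Lambda^{-1},\Lambda]$ is locally $C^{1,\beta}$ for some $\beta>0$. It is locally $C^{k+2,\alpha}$ if $F\in C^{k,\alpha}$. In a section which has height comparable to $1$ and is comparable to the unit ball, the corresponding interior estimates are uniform \cite{C90b,C91}.
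  \item[(D)] Let $O$ be a bounded open set, and let $w,\tilde w$ be convex on a convex neighbourhood of $\overline O$. If $\det D^2\tilde w\ge\det D^2w$ in $O$ and $\tilde w\le w$ on $\partial O$, then $\tilde w\le w$ in $O$.
\end{itemize}

We also need Savin's localization theorem and his pointwise boundary estimate \cite[Theorems 3.1 and 7.1]{Sav}, in the following form. We write $y=(y',y_n)$.

\begin{theorem}[Savin]\label{thm:savin}
  Let $D$ be a convex domain with $B_\sigma(\sigma e_n)\subset D\subset\{y_n>0\}\cap B_{1/\sigma}$. Let $w\in C(\overline D)$ be convex, with $\det D^2w=F$ for a continuous function $F\in[\Lambda^{-1},\Lambda]$ in $D$. Assume that $w\ge0$, that $w(se_n)=o(s)$ as $s\downarrow0$, and that
  \[
    \sigma|y|^2\le w(y)\le\sigma^{-1}|y|^2\quad\text{on }\partial D\cap\{y_n\le\sigma\}.
  \]
  \begin{itemize}
    \item[$(a)$] We have $w\le C|y|^{3/2}$ in $\overline D\cap B_c$, where $c,C$ depend only on $n,\Lambda,\sigma$.
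    \item[$(b)$] Let $\beta\in(0,1)$. Suppose also that $|F-F_0|\le M|y|^\beta$ in $D$ for a constant $F_0$, and that
          \[
            |y_n-p_1(y')|+|w(y)-p_2(y')|\le M|y'|^{2+\beta}\quad\text{on }\partial D\cap B_\sigma
          \]
          for quadratic forms $p_1,p_2$ of norm at most $M$. Then there is a symmetric matrix $A$ such that $C^{-1}I\le A\le CI$ and
          \[
            |w(y)-\tfrac12Ay\cdot y|\le C|y|^{2+\beta}\quad\text{in }\overline D\cap B_c,
          \]
          where $c,C$ now depend also on $\beta,M$.
  \end{itemize}
\end{theorem}

Part $(a)$ holds because the localization theorem gives $\{w<t\}\supset\overline D\cap B_{c\sqrt t/|\log t|}$ for small $t$. In $(b)$, the approximating polynomial has no linear part by $(a)$. The lower bound on $A$ follows from $A\geq0$, $|A|\le C$ and $\det A=F_0$.

\section{Continuity of the optimal map}\label{sec:int}

Under either hypothesis of Theorem \ref{thm:int}, the domain has the following property for some $\kappa\in(1-\frac2n,1]$. If $P$ is a foot of $y\in\Omega$ and $\nu=\frac{y-P}{|y-P|}$, there are $C_0,r_0>0$ such that
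\begin{equation}\label{eq:H}
  P+\xi-s\nu\notin\Omega\qquad\text{whenever }\ \xi\perp\nu,\quad C_0|\xi|^{1+\kappa}\le s\le r_0 .
\end{equation}
In the case of an exterior ball one takes $\kappa=1$. This is all we use about $\partial\Omega$ in this section.

\begin{lemma}\label{lem:key}
  If $x\in U$ and $y\in\Omega\setminus V$, then $G(x,y)>0$.
\end{lemma}

\begin{proof}
  Suppose that $G(x,y)=0$. Let $P$ be a foot of $y$, and let $\nu$ be as above. Then $G(P,y)=G(P,P)=0$, while $G(x,P)>0$ by \eqref{eq:inside}. Hence \eqref{eq:four} gives
  \begin{equation}\label{eq:transv}
    d(y)\,(x-P)\cdot\nu=G(x,P)>0 .
  \end{equation}

  The function $w:=G(\cdot,y)\geq0$ differs from $u$ by an affine function, and it vanishes at $x$ and $P$. By \eqref{eq:gap},
  \[
    w(z)=\tfrac12|z-P|^2-d(y)\,(z-P)\cdot\nu\qquad\text{for }z\notin\Omega .
  \]
  Take an orthonormal basis $e_1,\dots,e_{n-1}$ of $\nu^\perp$. For small $r$, the points $z_i:=P+re_i-C_0r^{1+\kappa}\nu$ lie outside $\Omega$ by \eqref{eq:H}, so $w(z_i)\le Cr^{1+\kappa}$.

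  Let $K_r$ be the simplex with vertices $x,P,z_1,\dots,z_{n-1}$. By convexity, $0\le w\le Cr^{1+\kappa}$ in $K_r$. By \eqref{eq:transv}, $|K_r|\ge cr^{n-1}$. The dilation of $K_r$ about $x$ by a small factor, independent of $r$, is contained in $U$. Applying (A) there, we obtain
  \[
    r^{n-1}\le Cr^{(1+\kappa)n/2}.
  \]
  This fails for small $r$, because $(1+\kappa)n/2>n-1$.
\end{proof}

\begin{proposition}\label{prop:homeo}
  The function $u$ is differentiable in $U$, and $Du:U\to V$ is a homeomorphism with inverse $Dv$.
\end{proposition}

\begin{proof}
  Let $x\in U$. By \eqref{eq:inside} and Lemma \ref{lem:key}, the compact convex set $\partial u(x)$ is contained in $V$. It is the contact set of $v$ with a supporting affine function, and $\Lambda^{-1}\le\det D^2v\le\Lambda$ in $V$. Since it has an extreme point, (B) shows that it is a single point. Dually, $\partial v(y)$ is a single point of $U$ for each $y\in V$. Thus $Du$ and $Dv$ are inverse to each other. They are continuous, being gradients of differentiable convex functions.
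\end{proof}

\begin{proposition}\label{prop:foot}
  If $x\in\Omega\setminus U$ and $P$ is a foot of $x$, then $\partial u(x)=\{P\}$.
\end{proposition}

\begin{proof}
  By \eqref{eq:feet}, $P\in\partial u(x)$. Suppose that $y\in\partial u(x)$ and $y\ne P$. The points $y_t:=P+t(y-P)$, $0\le t\le1$, belong to $\partial u(x)$. None of them lies in $V$, since $\partial v(V)=U$. Using first \eqref{eq:four} and then \eqref{eq:gap}, we find
  \[
    t\,(x-P)\cdot(y-P)=G(P,y_t)=\tfrac12\big(t^2|y-P|^2-d(y_t)^2\big).
  \]
  The middle term is non-negative. Letting $t\to0$ gives $(x-P)\cdot(y-P)=0$. Taking $t=1$ then gives $d(y)=|y-P|$.

  Let $\nu,\nu'$ be the unit vectors along $x-P$ and $y-P$. They are orthogonal. For small $t>0$, the point $P+t(\nu'-\nu)$ lies in $B_{d(y)}(y)\subset\Omega$. This contradicts \eqref{eq:H}, applied to the foot $P$ of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
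  By Propositions \ref{prop:homeo} and \ref{prop:foot}, $u$ is differentiable everywhere in $\Omega$. Hence $u\in C^1(\Omega)$, and $(ii)$ holds. Since $Du$ is injective in $U$, the function $u$ is strictly convex on each ball in $U$. By Lemma \ref{lem:MA}, it is an Alexandrov solution of
  \[
    \det D^2u=\frac{f}{g(Du)}\quad\text{in }U.
  \]
  The same is true of $v$ in $V$, with $f$ and $g$ exchanged. Repeated application of (C) gives $(i)$.
\end{proof}

\begin{remark}
  For $n=2$, the inequality $\det D^2u\ge\Lambda^{-1}$ already forces strict convexity, see \cite[Lemma 2.3]{Moo}. Then $w$ cannot vanish on the segment from $x$ to $P$ in Lemma \ref{lem:key}. So in the plane, Theorem \ref{thm:int}\,$(i)$ holds for every bounded domain.
\end{remark}

\section{Free boundaries and global regularity}\label{sec:fb}

In this section the hypotheses of Theorem \ref{thm:glob} are in force. Unless stated otherwise, constants may depend on $\Omega,f,g$, but not on the points under consideration.

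Let $P\in\partial\Omega$. By \eqref{eq:gap}, $\partial v(P)$ consists of the points outside $U$ which have $P$ as a foot. It is therefore a segment on the inner normal at $P$, and so is $\partial u(P)$. We define $h,h^*\geq0$ by
\begin{align*}
  \partial v(P) & =[P,x_P], & x_P & :=P+h(P)\nu(P),   \\
  \partial u(P) & =[P,y_P], & y_P & :=P+h^*(P)\nu(P).
\end{align*}
The two formulas in Theorem \ref{thm:glob}\,$(ii)$ then hold. The functions $h,h^*$ are upper semicontinuous, because $\{G=0\}$ is closed. By \eqref{eq:four}, $0\le G(x_P,y_P)=-h(P)h^*(P)$, and hence $hh^*=0$.

We put
\[
  w_P:=G(x_P,\cdot).
\]
This non-negative function differs from $v$ by an affine function. The derivative of $v$ at $P$ in the direction $\nu(P)$ equals $x_P\cdot\nu(P)$, so
\begin{equation}\label{eq:tangent}
  w_P(P+s\nu(P))=o(s)\qquad\text{as }s\downarrow0 .
\end{equation}

By \emph{coordinates at $P$} we mean orthonormal coordinates in which $P=0$ and $\nu(P)=e_n$. In a ball of fixed radius, $\Omega=\{y_n>b(y')\}$ with $|b(y')|\le C|y'|^2$. In that ball $d(y)\le|y_n|+C|y'|^2$. Thus \eqref{eq:gap} gives
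\begin{equation}\label{eq:lower}
  G(se_n,y)\ge\big(\tfrac12-C|y|\big)|y'|^2-sy_n\qquad\text{for }0\le s\le h(P).
\end{equation}

We first show that the inactive segments stop before the cut locus of $\partial\Omega$. The volume computation is adapted from the Dirichlet problem, see \cite{TW} and \cite[Proposition 3.2]{Sav}.

\begin{lemma}\label{lem:cut}
  There is $\delta>0$ such that, for every $P\in\partial\Omega$, the ball $B_R(P+R\nu(P))$ with $R=h(P)+\delta$ is contained in $\Omega$.
\end{lemma}

\begin{proof}
  Otherwise there are points $P_k\neq z_k$ of $\partial\Omega$ with
  \[
    |z_k-P_k|^2<2\big(h(P_k)+\tfrac1k\big)(z_k-P_k)\cdot\nu(P_k).
  \]
  Along a subsequence, $P_k\to P$, $z_k\to z$ and $h(P_k)\to s\le h(P)$. In the limit, $z$ is a foot of $x:=P+s\nu(P)\notin U$. Hence $z=P$ by Theorem \ref{thm:int}\,$(ii)$.

  Use coordinates at $P$ in which, along a further subsequence, $\frac{z_k-P_k}{|z_k-P_k|}\to e_1$. Dividing the inequality above by $|z_k-P_k|^2$ gives $s\,b_{11}(0)\ge1$. So $s>0$, and since $B_s(x)\subset\Omega$, we have $s\,b_{11}(0)=1$.

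  Let $w:=G(x,\cdot)$, so that $w(z)=\frac12|z|^2-sz_n$ on $\partial\Omega$. The function $\tau\mapsto w(\tau e_1,b(\tau e_1))$ is $C^3$ and non-negative. It vanishes at $0$ together with its first two derivatives, so it is $o(|\tau|^3)$.

  Fix $\varepsilon>0$, and set $t:=\varepsilon r^3$ for small $r>0$. Let $K_r$ be the simplex whose vertices are the points of $\partial\Omega$ lying over
  \[
    0,\qquad \pm re_1,\qquad \sqrt t\,e_i\quad(2\le i\le n-1).
  \]
  For $r$ small, with $c,C$ independent of $\varepsilon$,
  \[
    0\le w\le Ct\ \text{ in }K_r,\qquad
    |K_r|=\frac{r\,\big(b(re_1)+b(-re_1)\big)\,t^{\frac{n-2}2}}{n!}\ge\frac{c\,t^{n/2}}{\varepsilon}.
  \]

  Let $K_r'$ be the dilation of $K_r$ by the factor $\frac12$ about its centroid. As $r\to0$, the image of $K_r$ under $y\mapsto(y_1/r,\,y_n/r^2)$ converges to the triangle with vertices $(0,0)$ and $(\pm1,\frac1{2s})$. The image of $K_r'$ converges to a compact subset of the interior of this triangle, and that interior lies in $\{Y_1^2<2sY_2\}$. Moreover, $|y|^2=y_1^2+o(r^2)$ on $K_r$. Thus, for small $r$,
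  \[
    K_r'\subset\{|y|^2<2sy_n\}=B_s(x)\subset V,
  \]
  by \eqref{eq:ball}. Now (A) gives $|K_r'|\le Ct^{n/2}$, a contradiction if $\varepsilon$ is small.
\end{proof}

With $R$ as in Lemma \ref{lem:cut}, we have $(z-P)\cdot\nu(P)\le|z-P|^2/(2R)$ for $z\notin\Omega$. Hence there is $\mu>0$ such that, whenever $x=P+s\nu(P)$ and $0\le s\le h(P)+\frac\delta2$,
\begin{equation}\label{eq:sep}
  \tfrac12\big(|x-z|^2-d(x)^2\big)\ge\mu|z-P|^2\qquad\text{for all }z\notin\Omega .
\end{equation}
In particular, $w_P(z)\ge\mu|z-P|^2$ outside $\Omega$.

The next lemma is a barrier argument of the type used in \cite{TW}. It needs only the upper bound on $\det D^2v$, so it applies at every boundary point.

\begin{lemma}\label{lem:barrier}
  Let $0<a\le\mu/2$ and $M_a:=\Lambda(2a)^{1-n}$. There is $r_a>0$ with the following property. For every $P\in\partial\Omega$ and $0<r\le r_a$ there exists, in coordinates at $P$, a point $y\in\Ob\cap\partial B_r$ with
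  \[
    w_P(y)\le a|y'|^2+M_ay_n^2 .
  \]
\end{lemma}

\begin{proof}
  If there is no such point, then for small $\varepsilon>0$ the function
  \[
    \tilde w(y):=\varepsilon y_n+a|y'|^2+M_ay_n^2
  \]
  lies below $w_P$ on $\Ob\cap\partial B_r$. On $\partial\Omega\cap B_r$ we have
  \[
    \tilde w\le(C\varepsilon+a+CM_ar^2)|y|^2\le\mu|y|^2\le w_P,
  \]
  provided $r_a$ and $\varepsilon$ are small. Also $\det D^2\tilde w=2\Lambda\ge\det D^2w_P$ in $\Omega$. By (D), $\tilde w\le w_P$ in $\Omega\cap B_r$, which contradicts \eqref{eq:tangent}.
\end{proof}

\begin{lemma}\label{lem:cont}
  The functions $h,h^*$ are continuous, and
  \[
    \partial U=\{x_P:P\in\partial\Omega\},\qquad \partial V=\{y_P:P\in\partial\Omega\}.
  \]
\end{lemma}

\begin{proof}
  Suppose that $P_k\to P$ and $h(P_k)\to s<h(P)$. Use coordinates at $P$ and put $w:=G(se_n,\cdot)\geq0$. By \eqref{eq:four}, $w=w_P+(h(P)-s)y_n$, so $w\ge(h(P)-s)y_n^+$. Together with \eqref{eq:lower}, this gives $c_1>0$, depending on $s$ and $P$, such that
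  \[
    w(y)\ge c_1\big(|y'|^2+y_n^+\big)\qquad\text{near }0.
  \]
  Apply Lemma \ref{lem:barrier} at $P_k$ with $a=\frac12\min\{c_1,\mu\}$, and let $k\to\infty$. For each small $r$ we get a point $y\in\Ob\cap\partial B_r$ with
  \[
    \tfrac{c_1}2|y'|^2+c_1y_n^+\le M_ay_n^2\le M_a r\,y_n^++CM_ar^2|y'|^2 .
  \]
  The last inequality uses $y_n\ge-C|y'|^2$ in $\Ob$. This is impossible for small $r$. Hence $h$ is continuous, and dually so is $h^*$.

  Next, $\partial U\subset\Ob\setminus U=\{P+s\nu(P):0\le s\le h(P)\}$. Let $0\le s<h(P)$, and let $x_k\in\Ob$ converge to $P+s\nu(P)$. Any feet $P_k$ of $x_k$ converge to $P$. So $d(x_k)<h(P_k)$, and hence $x_k\notin U$, for large $k$. Thus $P+s\nu(P)\notin\partial U$. On the other hand, for $h(P)<s<h(P)+\delta$, the point $P+s\nu(P)$ has $P$ as a foot but is not in $\partial v(P)$. It therefore lies in $U$, and so $x_P\in\partial U$. The statement on $\partial V$ is dual.
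\end{proof}

Consequently, $Z=\{h=h^*=0\}$ is closed, and $\partial\Omega\setminus Z$ is the disjoint union of the relatively open sets $\{h>0\}$ and $\{h^*>0\}$. The following estimate controls the transition between them.

\begin{proposition}\label{prop:junction}
  For all $P\in Z$ and $y\in\R^n$,
  \[
    c|y-P|^2\le G(P,y)\le C|y-P|^2,\qquad c|y-P|^2\le G(y,P)\le C|y-P|^2 .
  \]
  Moreover, $|x-P|\le C|y-P|$ for all $x\in\partial v(y)$.
\end{proposition}

\begin{proof}
  Use coordinates at $P$. Here $w_P=G(P,\cdot)$, and $w_P\ge\frac14|y'|^2$ near $0$ by \eqref{eq:lower}. Take $a=\min\{\frac18,\frac\mu2\}$ and let $r$ be small. The point $y$ of Lemma \ref{lem:barrier} satisfies $\frac18|y'|^2\le M_ay_n^2$, so $|y_n|\ge cr$. Since $y_n\ge-Cr^2$, we conclude that
  \[
    |y|=r,\qquad y_n\ge cr,\qquad w_P(y)\le Cr^2 .
  \]
  The set $H:=\{|z|\le r,\ z_n\le-Cr^2\}$ lies outside $\Omega$, so $w_P(z)=\frac12|z|^2\le r^2$ on $H$. For small $r$, the convex hull of $H$ and $y$ contains $B_{c'r}$. By convexity, $w_P\le Cr^2$ in $B_{c'r}$. This proves the upper bound for $G(P,\cdot)$ near $P$. Away from $P$ it is clear, since $G$ is bounded on $\Ob\times\Ob$ and $w_P=\frac12|\cdot|^2$ outside $\Omega$. The upper bound for $G(\cdot,P)$ is dual.

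  By \eqref{eq:four},
  \[
    G(x,P)\ge x\cdot y-G(P,y)\ge x\cdot y-C|y|^2\qquad\text{for all }x,y\in\R^n.
  \]
  Maximizing in $y$ gives $G(x,P)\ge c|x|^2$, and the other lower bound is dual. Finally, if $G(x,y)=0$, then \eqref{eq:four} gives $c|x|^2\le G(x,P)\le x\cdot y$.
\end{proof}

Fix a small $\rho_0\in(0,1]$ such that coordinates at $P$ are valid in $B_{\rho_0}(P)$, and $\partial\Omega\cap B_r(P)$ is connected for $r\le\rho_0$. Put
\[
  \rho(P):=\min\{\rho_0,\dist(P,Z)\},
\]
with $\rho\equiv\rho_0$ if $Z$ is empty.

\begin{proposition}\label{prop:schauder}
  Let $h(P)>0$, $\rho=\rho(P)$ and $\beta=\alpha/2$. Then $\Omega\cap B_{\rho/2}(P)\subset V$. Moreover, there is a symmetric matrix $A_P$ with $C^{-1}I\le A_P\le CI$ such that, in coordinates at $P$,
  \begin{equation}\label{eq:expand}
    \big|w_P(y)-\tfrac12A_Py\cdot y\big|\le C\rho^{-\beta}|y|^{2+\beta}\qquad\text{in }\Ob\cap B_{c\rho}.
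  \end{equation}
\end{proposition}

\begin{proof}
  The connected set $\partial\Omega\cap B_\rho$ does not meet $Z$, so $h>0$ and $h^*=0$ on it. All feet of points of $\Omega\cap B_{\rho/2}$ lie in this set. Hence $\Omega\cap B_{\rho/2}\subset V$. We also have
  \begin{equation}\label{eq:lip}
    h(P)\le C\rho,\qquad w_P\text{ is $C\rho$-Lipschitz in }B_\rho .
  \end{equation}
  This is trivial if $\rho=\rho_0$. Otherwise it follows from the last assertion of Proposition \ref{prop:junction}, applied at a point of $Z$ nearest to $P$.

  \emph{Step 1: a convex subdomain.} Let
  \[
    R:=h(P)+\delta\rho,\qquad D:=B_R(Re_n)\cap B_{\rho/2}.
  \]
  Then $D\subset V$ by Lemma \ref{lem:cut}. By \eqref{eq:lip}, $\delta\rho\le R\le C\rho$ and $1-h(P)/R\ge c$.

  In $\overline D$ we have $|y|^2\le2Ry_n$. So for a small constant $\sigma$, the set $\Sigma:=\partial D\cap\{y_n\le\sigma\rho\}$ lies on the sphere $\{|y|^2=2Ry_n\}$. On $\Sigma$ we have $|y|\le C\sqrt\sigma\rho$ and $y_n^2\le C\sigma|y|^2$. Hence \eqref{eq:lower} gives
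  \[
    w_P(y)\ge\Big(\frac12-C\sqrt\sigma-\frac{h(P)}{2R}\Big)|y|^2\ge c|y|^2\qquad\text{on }\Sigma,
  \]
  once $\sigma$ is fixed small enough.

  For $y\in\Sigma$ let $z:=(y',b(y'))\in\partial\Omega$. Then
  \begin{equation}\label{eq:sliver}
    |y-z|\le C\rho^{-1}|y'|^2,\qquad w_P(z)=\tfrac12|z|^2-h(P)b(y')=p(y')+O(|y'|^3),
  \end{equation}
  where $p$ is a quadratic form of bounded norm. By \eqref{eq:lip}, it follows that $w_P(y)\le C|y'|^2$ on $\Sigma$. In view of \eqref{eq:tangent}, the function $\rho^{-2}w_P(\rho\,\cdot)$ on $\rho^{-1}D$ satisfies the hypotheses of Theorem \ref{thm:savin}, with constants independent of $P$.

  \emph{Step 2: a gradient estimate.} By Theorem \ref{thm:savin}\,$(a)$,
  \begin{equation}\label{eq:threehalf}
    0\le w_P(y)\le C\rho^{1/2}|y-P|^{3/2}
  \end{equation}
  in $\overline D\cap B_{c\rho}$. Any other point $y$ of $\Ob\cap B_{c\rho}$ lies on a vertical segment from $\partial\Omega$ to $\Sigma$, at whose endpoints $w_P\le C|y'|^2$. So \eqref{eq:threehalf} holds in all of $\Ob\cap B_{c\rho}$. The same estimate holds at every $Q\in\partial\Omega\cap B_{\rho/2}$, since $\rho(Q)$ is comparable to $\rho$.

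  Let $Q\in\partial\Omega$ with $r:=|Q-P|\le c\rho$, for a smaller $c$. The function $w_P-w_Q$ is affine, with gradient $x_Q-x_P$. It is bounded by $C\rho^{1/2}r^{3/2}$ on $\Omega\cap B_{2r}$, which contains a ball of radius comparable to $r$. Therefore $|x_Q-x_P|\le C\rho^{1/2}r^{1/2}$.

  Now let $y\in\Omega\cap B_{c\rho}$, with $c$ decreased once more, and let $Q$ be a foot of $y$. On $B_{d(y)}(y)$ we have $0\le w_Q\le C\rho^{1/2}d(y)^{3/2}$. By convexity, $|Dv(y)-x_Q|\le C\rho^{1/2}d(y)^{1/2}$. Altogether,
  \begin{equation}\label{eq:grad}
    |Dw_P(y)|=|Dv(y)-x_P|\le C\rho^{1/2}|y|^{1/2}\qquad\text{in }\Omega\cap B_{c\rho}.
  \end{equation}

  \emph{Step 3: the expansion.} In $D$ we have $\det D^2w_P=F:=g/f(Dv)$. By \eqref{eq:grad} and the boundedness of $F$,
  \[
    \Big|F(y)-\frac{g(P)}{f(x_P)}\Big|\le C\big(|y|/\rho\big)^{\alpha/2}\qquad\text{in }D.
  \]
  By \eqref{eq:sliver} and \eqref{eq:grad},
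  \[
    |w_P(y)-p(y')|\le C\rho^{-1/2}|y'|^{5/2}\qquad\text{on }\Sigma\cap B_{c\rho}.
  \]
  After rescaling, Theorem \ref{thm:savin}\,$(b)$ gives \eqref{eq:expand} in $\overline D\cap B_{c\rho}$. Along the vertical segments from $\partial\Omega$ to $\Sigma$, both $w_P$ and $\frac12A_Py\cdot y$ vary by at most $C\rho^{-1/2}|y'|^{5/2}$. So \eqref{eq:expand} extends to $\Ob\cap B_{c\rho}$.
\end{proof}

\begin{corollary}\label{cor:quad}
  If $h^*(P)=0$, then
  \begin{equation}\label{eq:quad}
    c|y-P|^2\le G(x_P,y)\le C|y-P|^2\qquad\text{for all }y\in\Ob .
  \end{equation}
  Moreover, $h$ and $h^*$ are Lipschitz.
\end{corollary}

\begin{proof}
  For $P\in Z$, \eqref{eq:quad} is part of Proposition \ref{prop:junction}. Let $h(P)>0$ and $\rho=\rho(P)$. For $|y-P|\le c\rho$, \eqref{eq:quad} follows from \eqref{eq:expand}. By \eqref{eq:sep}, the lower bound also holds outside $\Omega$. Convexity then gives $w_P\ge c\rho^2$ outside $B_{c\rho}(P)$. If $\rho=\rho_0$, this proves \eqref{eq:quad}, since $\Omega$ is bounded.

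  Otherwise choose $P_0\in Z$ with $|P-P_0|=\rho$. Then $|x_P-P_0|\le C\rho$, and \eqref{eq:four} gives
  \[
    w_P(y)=G(P_0,y)+G(x_P,P_0)-(x_P-P_0)\cdot(y-P_0).
  \]
  By Proposition \ref{prop:junction}, this yields the upper bound for $|y-P|\ge c\rho$. It yields the lower bound for $|y-P|\ge L\rho$, with $L$ a large constant. In the remaining range $c\rho\le|y-P|\le L\rho$ we use $w_P\ge c\rho^2$.

  Let $P,Q\in\partial\Omega$ be close. If $h^*(P)=h^*(Q)=0$, we estimate the affine function $w_P-w_Q$ as in Step 2 above, now using \eqref{eq:quad}. This gives $|x_P-x_Q|\le C|P-Q|$, and so $|h(P)-h(Q)|\le C|P-Q|$. If $h(P)=h(Q)=0$, there is nothing to prove. In the remaining case, say $h(P)>0$ and $h^*(Q)>0$, connectedness gives $P_0\in Z$ with $|P-P_0|\le2|P-Q|$. The first case, applied to $P$ and $P_0$, gives $h(P)-h(Q)=h(P)\le C|P-Q|$. The statement on $h^*$ is dual.
\end{proof}

We now pass from the boundary to the interior of the active regions.

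\begin{lemma}\label{lem:bilip}
  Let $x\in U$, $y=T(x)$ and $Q\in\partial\Omega$. Then
  \begin{equation}\label{eq:sepall}
    G(x,y_Q)\ge c|x-x_Q|^2,
  \end{equation}
  and
  \begin{equation}\label{eq:bilip}
    c|x-x_Q|\le|y-y_Q|\le C|x-x_Q|.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $P$ be a foot of $x$. Then $x-x_P=\ell\,\nu(P)$, where $\ell:=d(x)-h(P)>0$. We claim that
  \begin{equation}\label{eq:nondeg}
    G(x,P)\ge c\,\ell^2 .
  \end{equation}
  If $h^*(P)=0$, then \eqref{eq:four} and \eqref{eq:quad} give, for $0\le s\le\ell$,
  \[
    G(x,P)\ge\ell s-G(x_P,P+s\nu(P))\ge\ell s-Cs^2,
  \]
  and we choose $s$ to be a small multiple of $\ell$. If $h^*(P)>0$, then $x_P=P$. By \eqref{eq:four} and the dual of \eqref{eq:quad},
  \[
    G(x,P)=G(x,y_P)+\ell\,h^*(P)\ge c\,\ell^2 .
  \]
  This proves \eqref{eq:nondeg}.

  If $h(Q)=0$, then \eqref{eq:sepall} is the dual of \eqref{eq:quad}. Otherwise $y_Q=Q$, and \eqref{eq:gap} gives
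  \[
    G(x,Q)=G(x,P)+\tfrac12\big(|x-Q|^2-d(x)^2\big).
  \]
  If $\ell>\delta/2$, the right side is at least $c\delta^2$, which suffices because $\Omega$ is bounded. If $\ell\le\delta/2$, then \eqref{eq:nondeg}, \eqref{eq:sep} and the Lipschitz continuity of $P\mapsto x_P$ give
  \[
    G(x,Q)\ge c\big(|x-x_P|^2+|P-Q|^2\big)\ge c|x-x_Q|^2 .
  \]
  So \eqref{eq:sepall} holds in all cases.

  Finally, $G(x_Q,y_Q)=0$. Adding \eqref{eq:sepall} to its dual and using \eqref{eq:four}, we obtain
  \[
    c\big(|x-x_Q|^2+|y-y_Q|^2\big)\le(x-x_Q)\cdot(y-y_Q),
  \]
  which implies \eqref{eq:bilip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glob}]
  Part $(ii)$ follows from the definition of $h,h^*$ and Corollary \ref{cor:quad}.

  We prove $(i)$. Let $x\in U$, $y=T(x)$ and $r:=\dist(x,\partial U)$. By Lemma \ref{lem:cont} and \eqref{eq:bilip}, $r^*:=\dist(y,\partial V)$ is comparable to $r$. By \eqref{eq:sepall}, for a small constant $c_0$ the closure of the section
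  \[
    S:=\{\bar y:\ G(x,\bar y)<c_0r^2\}
  \]
  does not meet $\partial V$. It is convex and contains $y$, so $\overline S\subset V$.

  Apply \eqref{eq:bilip} with $y_Q$ a point of $\partial V$ nearest to $y$. It gives $|Dv-x|\le Cr$ in $B_{r^*}(y)$, and hence $S\supset B_{cr}(y)$. By (A), $|S|\le Cr^n$, so convexity yields $S\subset B_{Cr}(y)$.

  Thus $\tilde w(\xi):=r^{-2}G(x,y+r\xi)$ has a section at $0$ of height $c_0$ which is comparable to the unit ball. In this section,
  \[
    \det D^2\tilde w=\frac{g(y+r\xi)}{f(x+rD\tilde w(\xi))}.
  \]
  By (C), $D\tilde w$ satisfies a uniform interior H\"older estimate, and then so does the right side. A second application of (C) gives $|D^2v(y)|=|D^2\tilde w(0)|\le C$. Dually, $|D^2u|\le C$ in $U$.

  Let $\bar x\in U$. If $|x-\bar x|<r$, the Hessian bound gives $|T(x)-T(\bar x)|\le C|x-\bar x|$. If $|x-\bar x|\ge r$, the same follows from \eqref{eq:bilip}, applied to $x$ and to $\bar x$ with $x_Q$ a point of $\partial U$ nearest to $x$. The dual argument applies to $T^{-1}$. So $T$ extends to a bi-Lipschitz map $\overline U\to\overline V$, with $T(x_Q)=y_Q$.

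  For $x,\bar x\in\Omega\setminus U$ with feet $P,\bar P$, \eqref{eq:sep} and \eqref{eq:four} give
  \[
    2\mu|P-\bar P|^2\le G(x,\bar P)+G(\bar x,P)=(x-\bar x)\cdot(P-\bar P).
  \]
  So $T$ is Lipschitz on $\Omega\setminus U$ as well. Being continuous, it is uniformly Lipschitz on every segment in $\Omega$. Since $\partial\Omega$ is $C^3$, it is Lipschitz in $\Omega$.

  We prove $(iii)$. Fix $P$ with $h(P)>0$. Constants may now depend on $P$. We know that $Dv$ is Lipschitz, so \eqref{eq:grad} improves to $|Dw_P|\le C|y|$. Step 3 of Proposition \ref{prop:schauder} then gives \eqref{eq:expand} with $\beta=\alpha$, uniformly at all boundary points near $P$. Comparing the expansions at two such points $Q,Q'$ on a ball in $\Omega$ of radius comparable to $|Q-Q'|$, we get $|A_Q-A_{Q'}|\le C|Q-Q'|^\alpha$ in fixed coordinates.

  Let $y\in\Omega$ be near $P$, let $Q$ be its foot, and put $r=d(y)$. In $B_{r/2}(y)$, the function $w_Q-\frac12A_Q(\cdot-Q)\cdot(\cdot-Q)$ is $O(r^{2+\alpha})$. It solves a linear equation with coefficients
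  \[
    \int_0^1\operatorname{cof}\big(tD^2v+(1-t)A_Q\big)\,dt .
  \]
  These are uniformly elliptic, and by (C) they satisfy scale-invariant $C^\alpha$ bounds. The right side is $\det D^2v-\det A_Q$, which is $O(r^\alpha)$ and has bounded $C^\alpha$ seminorm. Interior Schauder estimates give
  \[
    |D^2v-A_Q|\le Cr^\alpha,\qquad[D^2v]_{C^\alpha}\le C\qquad\text{in }B_{r/4}(y).
  \]
  Hence $v|_\Omega$ is $C^{2,\alpha}$ up to $\partial\Omega$ near $P$. There it solves the uniformly elliptic Dirichlet problem
  \[
    \det D^2v=\frac{g}{f(Dv)}\ \text{ in }\Omega,\qquad v=\tfrac12|y|^2\ \text{ on }\partial\Omega .
  \]
  For smooth data it is therefore smooth up to the boundary near $P$, by Schauder theory \cite{GT}.

  By Lemma \ref{lem:cont}, $\mathcal F$ is the image of $\{h>0\}$ under $Q\mapsto x_Q$. This map is the boundary trace of $D(v|_\Omega)$. It is a $C^{1,\alpha}$ immersion because $A_Q$ is invertible, and it has the continuous inverse $T|_{\mathcal F}$. So $\mathcal F$ is an embedded $C^{1,\alpha}$ hypersurface, and it is smooth for smooth data.

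  Since $Du=(Dv)^{-1}$ in $U$, the function $u|_U$ has the asserted regularity up to $\mathcal F$. The dual argument applies to $\mathcal F^*$, and it gives the regularity of $u|_U$ up to $\{h^*>0\}$. As $\partial U\setminus Z=\mathcal F\cup\{h^*>0\}$, the proof is complete.
\end{proof}

\section{A singular example}\label{sec:ex}

We use Pogorelov's singular function \cite{Pog} as a lower barrier. This is a familiar way to produce singular solutions of the Dirichlet problem, see for example \cite[Section 4]{Moo}.

\begin{proof}[Proof of Theorem \ref{thm:ex}]
  Let $p:=2-\frac2n\in[\frac43,2)$ and $\eta:=\frac1{100}$. For small $\tau>0$ put
  \[
    w(x):=\tfrac12+\tau|x'|^p(1+\eta x_n^2),\qquad x\in \overline{B_2}.
  \]
  For $x'\neq0$ one computes
  \[
    \det D^2w=2\eta\,\tau^np^{n-1}(1+\eta x_n^2)^{n-2}\big(p-1-(p+1)\eta x_n^2\big)\ge c_0>0 .
  \]
  The Hessian in the variables $x'$ is positive definite there, and $w\in C^{1,1-2/n}$. So $w$ is convex in $B_2$, and $\det D^2w\ge c_0$ in the Alexandrov sense.

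  Choose $\tau$ so small that $w<2$ and $|Dw|<1$ on $\overline{B_2}$, and let
  \[
    \Omega:=\{x\in B_2:\ \tfrac12|x|^2<w(x)\}.
  \]
  Then $B_1\subset\Omega\Subset B_2$. For $|x|\ge1$, the function $\frac12|x|^2-w$ has positive radial derivative. Thus $\Omega$ is a star-shaped domain of class $C^{1,1-2/n}$, and $\pm e_n\in\partial\Omega$.

  Take $f\equiv c_0$ and $g\equiv1$. By Lemma \ref{lem:MA}, $\det D^2u\le c_0$ in $\Omega$. Also $u=\frac12|x|^2=w$ on $\partial\Omega$. So $u\ge w$ in $\Omega$ by (D), and hence $u\ge\frac12$ in $\R^n$. Since $u(\pm e_n)=\frac12$, the function $u$ attains its minimum at both points $\pm e_n$. This means that $\pm e_n\in\partial v(0)$.

  Therefore $v$ is not differentiable at the interior point $0$. Its gradient, which is the optimal map from $g$ to $f$, has no continuous representative.
\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{prop:pot}]
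  We reduce to the classical problem. Consider the continuous cost
  \[
    \tilde c(x,y):=\tfrac12\min\big\{|x-y|^2,\ d(x)^2+d(y)^2\big\}\qquad\text{on }\Ob\times\Ob .
  \]
  Fix $z_0\in\partial\Omega$. Let $\tilde\gamma$ be a $\tilde c$-optimal coupling of the measures
  \[
    f\,dx+\Big(1+\int_\Omega g\Big)\delta_{z_0}\qquad\text{and}\qquad g\,dy+\Big(1+\int_\Omega f\Big)\delta_{z_0}.
  \]
  By Kantorovich duality \cite{Vil}, there are continuous functions $\varphi,\psi$ on $\Ob$ with $\varphi(x)+\psi(y)\le\tilde c(x,y)$, and with equality $\tilde\gamma$-almost everywhere. Since $\tilde\gamma$ has an atom at $(z_0,z_0)$, we may normalize so that $\varphi(z_0)=\psi(z_0)=0$. Then $\varphi,\psi\le\frac12d^2$. We redefine both functions to be zero on $\R^n\setminus\Omega$, and obtain
  \begin{equation}\label{eq:dual}
    \varphi(x)+\psi(y)\le\tfrac12|x-y|^2\qquad\text{on }\R^n\times\R^n .
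  \end{equation}
  So the cost \eqref{eq:cost} of any admissible plan is at least
  \[
    \int_\Omega\varphi f+\int_\Omega\psi g=\int\tilde c\,d\tilde\gamma .
  \]

  This value is attained. Let $\pi$ be a Borel choice of foot. Keep the part of $\tilde\gamma$ on which $x,y\in\Omega$ and $|x-y|^2\le d(x)^2+d(y)^2$. Replace every other pair $(x,y)$ by the two pairs $(x,\pi(x))$ and $(\pi(y),y)$, and discard the pairs in $\partial\Omega\times\partial\Omega$. The result is an admissible plan of cost $\int\tilde c\,d\tilde\gamma$. Hence optimal plans exist, and each is concentrated on the set where equality holds in \eqref{eq:dual}.

  Let $u$ be the Legendre transform of $\frac12|\cdot|^2-\psi$, and let $v$ be the Legendre transform of $u$. Then $u\le\frac12|\cdot|^2-\varphi$ by \eqref{eq:dual}, and $v\le\frac12|\cdot|^2-\psi$. Both functions are finite and convex, they are conjugate to each other, and
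  \[
    0\le G(x,y)\le\tfrac12|x-y|^2-\varphi(x)-\psi(y).
  \]
  Thus $G$ vanishes almost everywhere with respect to each optimal plan. Finally, for $z\notin\Omega$ we have $u(z),v(z)\le\frac12|z|^2$ and $u(z)+v(z)\ge|z|^2$. So $u(z)=v(z)=\frac12|z|^2$.
\end{proof}

\end{document}
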